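\documentclass[12pt]{amsart}
\usepackage{amsfonts}
\usepackage{amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\AAA}{\mathcal{A}}
\newcommand{\FFF}{\mathcal{F}}
\newcommand{\KKK}{\mathcal{K}}
\newcommand{\NNN}{\mathcal{N}}
\newcommand{\OOO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Mixing and Singular Spectrum]
{Mixing and singular spectrum for area-preserving flows on surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass{37E35, 37A25, 37A30}
\keywords{Area-preserving flows, mixing, singular spectrum, Dehn twists}

\begin{abstract}
We find real analytic area-preserving flows, on closed surfaces of every genus at least two, that are mixing and yet have purely singular spectrum. Their fixed points are nondegenerate saddles and they have no saddle connections. The spectrum can also be made singular to that of any mixing flow given in advance.
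\end{abstract}
\maketitle

\section{Introduction and Statement of Theorems}
Let $X$ be a closed oriented surface with an area form $\Omega$. A closed $1$-form $\eta$ on $X$ determines a vector field $V$ by $\Omega(V,\cdot)=\eta$, and the flow $\phi_t$ of $V$ preserves area. Every area-preserving flow arises in this way. Its fixed points are the zeroes of $\eta$, and an orbit running from a saddle to a saddle is called a saddle connection. The flow acts on $L^2(X,\Omega)$ by $U_tu=u\circ\phi_t$, and each $u$ has a spectral measure $\mu_u$, defined by
$$\langle U_tu,u\rangle=\int_\R e^{it\xi}\,d\mu_u(\xi).$$
A finite measure on $\R$ whose Fourier transform vanishes at infinity is called a \emph{Rajchman measure}. The flow is \emph{mixing} exactly when $\mu_u$ is Rajchman for every $u$ of mean zero. We say that the spectrum is \emph{singular to} a measure $\nu$ if every $\mu_u$ is, and that it is \emph{purely singular} if it is singular to Lebesgue measure.

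Mixing on surfaces has a long history. Kochergin (\cite{Ko}) found mixing flows with degenerate fixed points. When the fixed points are nondegenerate, a typical flow with saddle loops homologous to zero is mixing on its minimal components (\cite{KhSi}, \cite{Ra}), whereas a typical minimal flow is not mixing (\cite{Ul1}). Chaika and Wright (\cite{ChWr}) showed that the last statement has exceptions by constructing one in genus $5$.

Much less is known about the spectrum; see the questions in \cite{FFK} and \cite{Ul2}. Fayad, Forni and Kanigowski (\cite{FFK}) proved that certain mixing flows on the torus, with a strongly degenerate fixed point, have countable Lebesgue spectrum. Purely singular spectrum was obtained for examples in \cite{FrLe1}, for typical flows of genus $2$ with isomorphic saddles in \cite{CFKU}, and for typical minimal flows of any genus in \cite{FKU}. None of the flows in this second group is mixing.

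A Rajchman measure can be singular, and Fayad (\cite{Fa}) built smooth mixing flows with purely singular spectrum on the three-dimensional torus. His construction uses two directions transverse to the flow. As far as we know, it has remained open whether the same can happen on a surface. We show that it can.

\begin{thm}\label{thm:main}
For every $g\geq2$ there is a real analytic area-preserving flow on a closed orientable surface of genus $g$ that is mixing and has purely singular spectrum. Its fixed points are $2g-2$ nondegenerate saddles, and it has no saddle connections.
\end{thm}

The time one map is then an analytic area-preserving surface diffeomorphism that is mixing and has singular spectrum. Host (\cite{Ho}) proved that every transformation with these two properties is mixing of all orders.

Two flows are \emph{spectrally disjoint} if the spectral measures of functions of mean zero for one are singular to those for the other.

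\begin{thm}\label{thm:disjoint}
Given countably many mixing flows on standard probability spaces, the flow in Theorem~\ref{thm:main} can be chosen spectrally disjoint from all of them. In particular, in each genus $g\geq 2$ there are uncountably many such flows that are pairwise spectrally disjoint.
\end{thm}

Both statements come from the following one, in which a single foliation serves for all area forms.

\begin{thm}\label{thm:general}
Let $g\geq2$ and let $\nu$ be a Rajchman measure. There are a surface $X$ of genus $2$, an unbranched cover $\hat X\to X$ of genus $g$, and a smooth closed $1$-form $\eta$ on $X$ with the following properties.
\begin{enumerate}
\item The zeroes of $\eta$ are two nondegenerate saddles $P$ and $Q$, and there are no saddle connections.
\item For every smooth area form $\Omega$ on $X$, the lift to $\hat X$ of the flow of $(\eta,\Omega)$ is ergodic and its spectrum is singular to $\nu$.
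\item The lifted flow is mixing whenever the eigenvalues of $V$ at $P$ differ from those at $Q$.
\end{enumerate}
\end{thm}

The construction resembles the one by which Cheung, Hubert and Masur (\cite{CHM}) found nonergodic directions. They pass from one splitting of a surface to the next by a high power of a Dehn twist. The area affected is that of a thin cylinder, and it is governed by a ratio of lengths that is reset at every step. We twist cylinder decompositions in place of slits, and we vary the form in place of the direction, as in the method of Anosov and Katok (\cite{AnKa}). Each decomposition has one cylinder of almost full area and one of very small area. The ratio $\lambda$ of their widths can be reset at every step. Our main estimate says that the flow shears at a rate proportional to $\log\lambda$, up to a bounded error, \emph{however large the power of the twist is}. If the ratios stay bounded the spectrum is singular, and if they tend to infinity the flow is mixing. If they tend to infinity slowly enough, both conclusions hold.

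Several ideas are borrowed. Mixing by shear is due to Kochergin (\cite{Ko}). That an almost invariant set can make symmetric singularities act asymmetrically is the idea of \cite{ChWr}; it was used in \cite{FKZ} to cancel a given shear. The criterion for singular spectrum is that of \cite{FrLe2} and \cite{CFKU}. Letting a parameter grow slowly in order to combine mixing with a spectral property is familiar from rank one constructions (\cite{Ry}). We prove the two criteria in the form that we need.

Our examples are very special, and the proof gives no explicit rate for the growth of $\lambda$. It does not decide the spectral type of the flows in \cite{Ko}, \cite{KhSi} or \cite{ChWr}.

\section{Background}
In this section $\eta$ is a smooth closed $1$-form whose zeroes are nondegenerate saddles, and $\Omega$ is a positive area form of class $C^2$. The oriented orbits depend only on $\eta$. The words \emph{above} and \emph{below} refer to the values of a local primitive of $\eta$. The \emph{weight} $c_Z$ of a saddle $Z$ is the reciprocal of the positive eigenvalue of $V$ at $Z$.

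\subsection{Sections and return times}
A \emph{section} is a finite disjoint union $J$ of closed transversals that meets every nonconstant orbit, and every half orbit that does not converge to a saddle. We orient $J$ and measure lengths on it by $\eta$, writing $|E|$ for the measure of $E\subset J$. Let $T$ be the first return map and $f$ the return time. They are defined off the finite set $D=\bigcup_Z D_Z$, where $D_Z$ consists of the last points of $J$ on the two separatrices entering $Z$. The map $T$ preserves length and is a translation on each arc of $J\setminus D$. In the coordinates $(x,s)\mapsto\phi_sx$, $0\leq s<f(x)$, the area element is $dx\,ds$. We write $S_nF=\sum_{j=0}^{n-1}F\circ T^j$.

A section remains a section under $C^1$ small perturbations of $\eta$ with the same zeroes. The set $D$ and the branches of $T$ vary continuously.

Fix an odd function $\psi$ that is continuous and nonincreasing on $(0,\infty)$ and equals $1/z$ near $0$. Assume that it vanishes for $|z|$ greater than a quarter of the length of the shortest component of $J$. Put
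$$\Psi^Z(x)=\sum_{a\in D_Z}\psi(x-a),\qquad \delta(x)=\min(1,\dist(x,D)),$$
where $x-a$ is the signed distance along $J$, and a term is zero if $x$ and $a$ are on different components.

\begin{lemma}\label{lem:roof}
There is a constant $C$ such that $C^{-1}\leq f\leq C(1+|\log\delta|)$ and
$$f'=-\sum_Zc_Z\Psi^Z+h,\qquad |h|\leq C\delta^{-1/2},\qquad |f''|\leq C\delta^{-2}.$$
For fixed $\Omega$, the constant can be kept bounded as $\eta$ varies in a small $C^\infty$ neighborhood, independent of $\Omega$, of a given form.
\end{lemma}
\begin{proof}
Only the points near some $a\in D_Z$ matter. Choose a Morse chart at $Z$ in which $\eta=d(x_1x_2)$ and the area element is $\rho\,dx_1dx_2$. Then $c_Z=\rho(0)$. The orbit of $a+z$ crosses a square $|x_i|\leq b$ along the hyperbola $x_1x_2=z$. The time it spends outside the square before returning to $J$ is a $C^2$ function of $z$ on each side of $0$, with bounded derivatives. Suppose the crossing is in the first quadrant, the other cases being the same. The time spent in the square is the sum of
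$$F(z)=\int_{\sqrt z}^{b}\rho(x_1,z/x_1)\,\frac{dx_1}{x_1}$$
and the symmetric integral in $x_2$. We have
$$F'(z)=-\frac{\rho(\sqrt z,\sqrt z)}{2z}+\int_{\sqrt z}^b\partial_2\rho(x_1,z/x_1)\,\frac{dx_1}{x_1^2}=-\frac{c_Z}{2z}+O(z^{-1/2}),$$
and a second differentiation gives $F''(z)=O(z^{-2})$. The constants depend only on finitely many derivatives of the Morse charts, and these can be chosen uniformly for nearby forms.
\end{proof}

\subsection{Shear and mixing}
The following version of Kochergin's argument asks for shear only along orbit segments whose two endpoints are well placed.

\begin{prop}\label{prop:shear}
Suppose the flow is ergodic. Suppose also that for all $\theta>0$ and $R>0$, and for all sufficiently large $\ell$, there is a set $G\subset J$ with $|J\setminus G|<\theta$ such that
$$|S_nf'(x)|\geq R\ell\quad\text{whenever}\quad \ell/2\leq n\leq2\ell,\quad x\in G,\quad T^nx\in G.$$
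Then the flow is mixing.
\end{prop}
\begin{proof}
Let $u$ be continuous, of mean zero, with $|u|\leq1$. Consider a box $\{\phi_sx:x\in J_0,\ s_0\leq s\leq s_1\}$, where $J_0$ is an arc of $J$ and $0\leq s_0<s_1<\inf_{J_0}f$. The indicator functions of boxes span a dense subspace of $L^2$, so it is enough to show that the integral of $u\circ\phi_t$ over the box tends to $0$.

Fix $\kappa>0$. By the ergodic theorem there is $A$ such that both averages $u^\pm(p)=A^{-1}\int_0^Au(\phi_{\pm r}p)\,dr$ have modulus less than $\kappa$ outside a set of area $\kappa$. Given $t$, let $\ell$ be $t$ divided by the mean of $f$. For $p=\phi_sx$ with $0\leq s<f(x)$, write $\phi_tp=\phi_r(T^nx)$ with $0\leq r<f(T^nx)$. Call $p$ \emph{good} if
\begin{enumerate}
\item[(a)] $\ell/2\leq n\leq2\ell$, $r\leq B$, and $|u^\pm(\phi_tp)|<\kappa$;
\item[(b)] $\delta(T^jx)\geq1/(B\ell)$ for $0\leq j\leq2\ell$, and $\sum_{j=0}^{\lfloor2\ell\rfloor}\delta(T^jx)^{-2}\leq B^2\ell^2$;
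\item[(c)] $|S_nf'(x)|\geq R\ell$.
\end{enumerate}
The first part of (b) fails on a set of $x$ of measure $O(1/B)$. So does the second, by Markov's inequality, because the integral of $\delta^{-2}$ over $\{\delta\geq1/(B\ell)\}$ is $O(B\ell)$. Since $f$ is integrable, the area lying over a subset of $J$ of small measure is small. Using the ergodic theorem and the invariance of area for (a), we can fix $B$ so that (a) and (b) hold outside area $3\kappa$ for all large $t$. Invariance of area also shows that $p$ and $\phi_tp$ both lie over $G$ outside a set of small area. Hence, for any $R$, the points that are not good have area at most $4\kappa$ once $t$ is large.

Let $p$ be good and put $\Delta=A/|S_nf'(x)|\leq A/(R\ell)$. If $R\geq2AB$, then by (b) the maps $T^j$, $j\leq n$, are translations on $[x,x+\Delta]$, and $S_nf''=O(B^2\ell^2)$ there. Taylor's formula gives, for $0\leq z\leq\Delta$,
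$$\phi_t\phi_s(x+z)=\phi_{r(z)}(T^nx+z),\qquad r(z)=r\pm\frac{Az}{\Delta}+O\Bigl(\frac{A^2B^2}{R^2}\Bigr).$$
Take $R$ large and then $t$ large. The times $r(z)$ are bounded by $A+B+1$. So by uniform continuity $u(\phi_t\phi_s(x+z))$ is within $\kappa$ of $u(\phi_{\pm Az/\Delta}\phi_tp)$. By (a), the average of $u\circ\phi_t\circ\phi_s$ over $[x,x+\Delta]$ has modulus at most $2\kappa$.

Now fix $s$ and a compact set of points $x\in J_0$ for which $\phi_sx$ is good. For fixed $t$ the lengths $\Delta$ are bounded below, by (b). Starting from the first point of the compact set, and passing each time to its first point not yet covered, we cover it by finitely many disjoint arcs $[x,x+\Delta)$. Only the last can leave $J_0$, and by at most $A/(R\ell)$. Therefore
$$\Bigl|\int_{J_0}u(\phi_t\phi_sx)\,dx\Bigr|\leq2\kappa|J|+|\{x\in J_0:\phi_sx\text{ is not good}\}|+\frac{A}{R\ell}.$$
Integrating in $s$ and letting $t\to\infty$ gives a bound $O(\kappa)$, as required.
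\end{proof}

\subsection{Weak limits and singular spectrum}
We say that a probability measure $\pi$ on $\R$ has \emph{exponential tails} if $\pi\{|r|>b\}\leq Ce^{-b/C}$ for some $C$ and all $b>0$.

\begin{lemma}\label{lem:weak}
Suppose that $t_m\to\infty$ and $U_{t_m}\to\int U_{-r}\,d\pi(r)$ weakly, where $\pi$ has exponential tails. Then the spectrum is singular to every Rajchman measure $\nu$.
\end{lemma}
\begin{proof}
Otherwise there is $u\neq0$ with $\mu_u\ll\nu$. A complex measure absolutely continuous with respect to $\nu$ also has Fourier transform vanishing at infinity, so $U_{t_m}u\to0$ weakly. Thus, with $\hat\pi(\xi)=\int e^{-ir\xi}d\pi(r)$,
$$0=\Bigl\|\int U_{-r}u\,d\pi(r)\Bigr\|^2=\int|\hat\pi|^2\,d\mu_u.$$
The function $\hat\pi$ is real analytic and $\hat\pi(0)=1$, so its zero set is countable. A Rajchman measure has no atoms. Hence $\mu_u=0$, a contradiction.
\end{proof}

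\section{Preliminary lemmas}

\subsection{Two-cylinder forms}
From now on $X$ has genus $2$ and $d=g-1$. The \emph{width} of a cylinder of closed orbits is the integral of $\eta$ across it.

\begin{definition}
A \emph{two-cylinder form} is a closed form with two saddles $P,Q$ and no other zeroes, whose orbits are arranged as follows. The separatrices form a loop $e_P$ at $P$, a loop $e_Q$ at $Q$, a saddle connection $e_+$ from $P$ to $Q$, and a saddle connection $e_-$ from $Q$ to $P$. Their complement consists of two cylinders $M$ and $I$, where $I$ is bounded below by $e_P$ and above by $e_Q$. If $M$ has width $w$, then $I$ has width $\lambda w$ for a positive integer $\lambda$, called the \emph{ratio}.
\end{definition}

An orbit that approaches $P$ just above $e_P$ leaves along $e_P$. Hence one that approaches $P$ just above $e_-$ leaves along $e_+$. In the same way, an orbit that approaches $Q$ just below $e_+$ leaves along $e_-$.

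Here is an example. Form $M$ from a row of three unit squares, with top sides labelled $e_P,e_+,e_-$ and bottom sides labelled $e_+,e_Q,e_-$. Form $I$ from a fourth square, with bottom $e_P$ and top $e_Q$. Gluing sides with equal labels gives a translation surface $X$ with two simple zeroes, and $\eta_0=dy/4$ is a two-cylinder form on it. The two vertical closed geodesics through the centers of the squares form a section $J$ of total length $1$. We keep this $J$ for the rest of the paper.

One of these geodesics crosses $M$ exactly once. So there is $\chi\in H^1(X;\Z)$ with $\chi(M)=1$, where $\chi(M)$ denotes the value of $\chi$ on a closed orbit in $M$. Let $\hat X$ be the cyclic cover of degree $d$ defined by $\chi$ modulo $d$. It is connected and has genus $g$. Lifts to $\hat X$ will carry a hat.

Let $\FFF$ be the space of smooth closed forms with the same $1$-jets as $\eta_0$ at $P$ and $Q$, with a complete metric for the $C^\infty$ topology. For a given $\Omega$, the weights $c_P,c_Q$ are the same for all these forms. Fix a closed neighborhood $\NNN_0$ of $\eta_0$ in $\FFF$ in which $P$ and $Q$ are the only zeroes, $J$ is a section, and Lemma~\ref{lem:roof} holds uniformly with one function $\psi$. Assume also that $\frac34\eta_0\leq\eta\leq\frac54\eta_0$ along $J$ for all $\eta\in\NNN_0$.

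For a two-cylinder form in $\NNN_0$, the set $M\cap J$ consists of some number $q$ of arcs of length $w$, which $T$ permutes cyclically, with $T^q$ the identity on each. For $x$ in such an arc, let $\vartheta(x)$ be the distance from $x$ to the nearer endpoint, divided by $w$. Put
$$K(\theta)=\{x\in M\cap J:\vartheta(x)\geq\theta\}.$$

\subsection{Twisting and the change of ratio}
Let $\eta$ be a two-cylinder form in the interior of $\NNN_0$ with $\chi(M)\equiv1\pmod d$, and let $\lambda'$ be a positive integer. Choose a simple closed transversal $\gamma$ that starts on $e_P$, crosses $I$, $e_Q$ and $M$ once each, and closes up. Thicken it to a thin annulus $\AAA$ with coordinates
$$(y,s)\in\R/(1+\lambda)w\Z\times[-1,1],$$
in which $\eta=dy$ and $s$ increases along orbits. The loops $e_P$ and $e_Q$ cross $\AAA$ at $y=0$ and $y=\lambda w$. We identify $\gamma$ with the circle $s=1$.

Let $\alpha=b(s)\,ds$, where $b$ is supported in $(-1,1)$ and has integral $1$. Let $\beta=dk$, where $k$ equals $1$ near $Q$ and is supported in a small disc about $Q$ disjoint from $\AAA$, $J$ and $P$. For a large multiple $N$ of $d$, put
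$$\eps=w/N,\qquad\eta'=\eta+\lambda'\eps\,\beta-\eps\,\alpha.$$
Then $\eta'\in\FFF$ and $\eta'\to\eta$ as $N\to\infty$. Objects attached to $\eta'$ will carry a prime. A \emph{turn} is a half-open segment of an orbit of $\eta'$ from one visit to $\gamma$ to the next.

\begin{lemma}\label{lem:twist}
For large $N$, the form $\eta'$ is a two-cylinder form with $w'=\eps$ and ratio $\lambda'$. A turn starting at $y$ ends at $y+\eps$, and the closed orbits in $M'$ consist of $(1+\lambda)N$ turns. As $N\to\infty$, the cylinder $I'$ shrinks to the closed curve $e_+\cup e_-$, while the number of points of $J$ on each of $e'_+$ and $e'_-$ tends to infinity. The curve $\gamma$ can be chosen so that $\chi(M')\equiv1\pmod d$.
\end{lemma}
\begin{proof}
First consider $\eta+t\beta$ for small $t>0$. In the disc about $Q$ write $\eta=dH$ with $H(Q)=0$. The new primitive $H+tk$ equals $H$ near the boundary of the disc and has critical value $t$. So an orbit still leaves the disc at the level at which it entered, but it passes above $Q$ only if this level exceeds $t$.

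The only regular orbits whose routes change are those at levels between $0$ and $t$. The ones that run along $e_Q$ now close up after following $e_Q$, and they enlarge $I$ to width $\lambda w+t$. The ones that run along $e_+$ turn onto $e_-$ at $Q$ and back onto $e_+$ at $P$. They fill a new cylinder $I'$ of width $t$, disjoint from $\AAA$, bounded below by a loop $e'_P$ and above by a loop $e'_Q$. Every regular orbit outside $I'$ is closed and meets $\gamma$ once. The remaining two loops, at $P$ and $Q$, meet $\gamma$ at $y=0$ and $y=\lambda w+t$.

Now take $t=\lambda'\eps$ and subtract $\eps\alpha$. Nothing changes outside $\AAA$, and crossing $\AAA$ increases $y$ by $\eps$. The numbers $0$, $\lambda w+t$ and $(1+\lambda)w$ are all multiples of $\eps$. So the orbits through the points $y\notin\eps\Z$ close up after $(1+\lambda)N$ turns, and they fill a single cylinder $M'$ of width $\eps$. The separatrix that leaves $P$ along $e_P$ reaches $Q$ after about $\lambda N$ turns. The one that leaves $Q$ along $e_Q$ reaches $P$ after about $N$ turns. These are $e'_+$ and $e'_-$, and the statement about $J$ follows.

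Finally, in homology,
$$[M']=[\gamma]+(\lambda N+\lambda')[I]+(N-\lambda')[M].$$
Since $d$ divides $N$, the residue of $\chi(M')$ does not depend on $N$. A Dehn twist of $\gamma$ in $M$ keeps $\gamma$ transverse and changes this residue by $\pm1$, so the residue can be made equal to $1$.
\end{proof}

The last formula shows that the new closed orbits are obtained from $\gamma$ by high powers of the Dehn twists in the old cylinders. Note also that $|I'\cap J|=O(\eps)$, whatever ratio $\lambda'$ was prescribed.

\subsection{The ratio and the shear}
Put $\sigma_P=-1$ and $\sigma_Q=1$. The next lemma computes the shear along a closed orbit. It is essential that the error does not depend on $\eta$ or $N$.

\begin{lemma}\label{lem:closed}
For large $N$, the form $\eta'$ has the following property, which we write without primes: for $Z=P,Q$ and all $x\in M\cap J$,
\begin{equation}\label{eq:closed}
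\bigl|\,w\,S_q\Psi^Z(x)-\sigma_Z\log\lambda\,\bigr|\leq\frac{9}{\vartheta(x)}.
\end{equation}
\end{lemma}
\begin{proof}
Let $\psi_\eps(z)$ equal $\psi(z)$ for $|z|\geq\eps$ and $0$ otherwise. This function is odd and has total variation $4/\eps$. The orbit of $x$ has one point $x_j$ in each of the $q'$ arcs of $M'\cap J$. These arcs are disjoint, have length $\eps$, and contain no point of $D'$. Hence for $a\in D'$,
$$\Bigl|\eps\sum_j\psi_\eps(x_j-a)-\int_{M'\cap J}\psi_\eps(z-a)\,dz\Bigr|\leq4.$$
At most one $x_j$ on each side of $a$ is within $\eps$ of $a$, and its distance from $a$ is at least $\vartheta'(x)\eps$. So replacing $\psi_\eps$ by $\psi$ in the sum adds an error of at most $2/\vartheta'(x)$. The integral of $\psi_\eps(z-a)$ over $J$ is zero, so its integral over $M'\cap J$ is minus its integral over $I'\cap J$.

The set $I'\cap J$ consists of a fixed number of arcs of length $\lambda'\eps$. As $N\to\infty$ they shrink to the distinct points of $(e_+\cup e_-)\cap J$. One point of $D'_P$ lies on $e'_P$, and so it is the lower endpoint of one of these arcs. That arc contributes $\int_\eps^{\lambda'\eps}dz/z=\log\lambda'$. The other arcs stay a definite distance away and contribute $o(1)$. The second point of $D'_P$ tends to a point of $e_P$. It stays away from all the arcs and contributes $o(1)$. Thus
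$$\sum_{a\in D'_P}\int_{M'\cap J}\psi_\eps(z-a)\,dz=-\log\lambda'+o(1).$$
For $Q$ the point on $e'_Q$ is an upper endpoint, and the sign is reversed. The total error is at most $8+4/\vartheta'(x)+o(1)$, which is less than $9/\vartheta'(x)$ because $\vartheta'(x)\leq1/2$.
\end{proof}

\begin{definition}
A two-cylinder form in the interior of $\NNN_0$ has \emph{order} $m\geq1$ if it satisfies \eqref{eq:closed}, if
$$\chi(M)\equiv1\pmod d,\qquad\lambda\leq2^m,\qquad|I\cap J|\leq\frac1{4m},$$
and if each of its saddle connections meets $J$ at least $m$ times. For such a form we put
$$L=\frac qw,\qquad\tau=\frac{\log\lambda}{qw}.$$
\end{definition}

For a form of order $m$ we have $\frac12\leq qw\leq\frac54$ and $q\geq m\geq\log\lambda$. By Lemmas~\ref{lem:twist} and~\ref{lem:closed}, twisting $\eta_0$ with $\lambda'=1$ and $N$ large gives a form of order $1$. If $\eta$ has order $m$ and $\lambda'\in\{\lambda,2\lambda\}$, then $\eta'$ has order $m+1$ for large $N$. Here we use that the loops $e'_P,e'_Q$ meet $J$ as often as $e_+\cup e_-$ does, that is, at least $2m$ times.

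We now pass from closed orbits to orbit segments of any length. Large terms occur while an orbit crosses $I$, and we avoid estimating them by comparing with a full period.

\begin{lemma}\label{lem:long}
There is an absolute constant $C_1$ with the following property. Let $\eta$ have order $m$, let $\lambda'\in\{\lambda,2\lambda\}$, and let $1/m\leq\theta\leq1/8$. For large $N$ there is a finite union of arcs $G\subset K'(\theta)$ with $|J\setminus G|\leq C_1\theta$ such that, for $Z=P,Q$,
$$\bigl|S'_n\Psi'^Z(x)-\sigma_Zn\tau\bigr|\leq C_1n/\theta^2$$
whenever $n\geq L$, $x\in G$ and $T'^nx\in G$.
\end{lemma}
\begin{proof}
All implied constants below are absolute. Let $B$ be the set of points of $M'\cap J$ lying on a turn that starts in $\gamma\cap M$ at distance at least $\theta w$ from the boundary of $M$. As $N\to\infty$ these turns converge uniformly to closed orbits of $\eta$. So for large $N$ the set $B$ is contained in $K(\theta/2)$, and it contains all but finitely many points of $K(2\theta)$. The starting points of the turns of a closed orbit go once around $\gamma$ in steps of $\eps$. Hence \emph{the visits of a periodic orbit of $T'$ to $B$ form a single run in each period.}

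Suppose first that $x,\dots,T'^{j-1}x$ all lie in $B$. Cut this segment into blocks of length $q$ and a remainder. For large $N$, the sum of $\Psi'^Z$ over a block differs by at most $1$ from the value of $S_q\Psi^Z$ at the first point of the block. By \eqref{eq:closed} that value is $\sigma_Zq\tau+O(q/\theta)$. Each of the fewer than $q$ remaining terms is $O(1/(\theta w))$, and $q\tau\leq L$. Therefore
\begin{equation}\label{eq:inside}
S'_j\Psi'^Z(x)=\sigma_Zj\tau+O\bigl((|j|+L)/\theta\bigr).
\end{equation}
With the convention $S'_jF=-(S'_{-j}F)\circ T'^j$, this also holds for $j<0$ if the orbit stays in $B$ between the times $j$ and $0$.

Next, $q'w'\to qw+|I\cap J|$ as $N\to\infty$. Since $|I\cap J|\log\lambda\leq1/4$ and $\lambda\leq\lambda'\leq2\lambda$, we get $\tau'=\tau+O(1)$. Lemma~\ref{lem:closed} then gives, for $x\in K'(\theta)$,
\begin{equation}\label{eq:period}
S'_{q'}\Psi'^Z(x)=\sigma_Zq'\tau+O(q'/\theta).
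\end{equation}

Let $G$ be the set of $x\in K'(\theta)$ with $T'^jx\in B$ for $0\leq j\leq\theta q'$. The complements of $K'(\theta)$ and of $B$ have measure $O(\theta)$, since $\theta\geq1/m$. The set of $x\in B$ with $T'x\notin B$ meets each periodic orbit in $M'$ once, so it has measure $w'$. The points that leave $B$ within $\theta q'$ steps therefore have measure at most $(\theta q'+1)w'=O(\theta)$. Thus $|J\setminus G|=O(\theta)$.

Let $x,T'^nx\in G$ with $n\geq L$. If $n\leq\theta q'$, the whole segment lies in $B$ and \eqref{eq:inside} applies. Suppose $n>\theta q'$. The points $x$ and $T'^nx$ belong to the single run of their periodic orbit in $B$. So we can write $n=pq'+j$, where $p\geq0$, $|j|<q'$, and the orbit of $x$ stays in $B$ between the times $0$ and $j$. By \eqref{eq:inside} and \eqref{eq:period},
$$S'_n\Psi'^Z(x)=p\,S'_{q'}\Psi'^Z(x)+S'_j\Psi'^Z(x)=\sigma_Zn\tau+O\bigl((n+q')/\theta\bigr).$$
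Since $q'<n/\theta$, the lemma follows.
\end{proof}

\section{Proof of Theorem~\ref{thm:general}}
Let $\Omega_0$ be a smooth area form. Let $\KKK_m$ be the closure in the $C^2$ topology of the set of smooth forms $\rho\,\Omega_0$ with $\rho\geq1/m$ and $\|\rho\|_{C^3}\leq m$. These sets are compact and increasing, and every smooth positive area form belongs to one of them. Fix a Riemannian metric on $\hat X$.

The next proposition carries out the induction. Objects attached to $\eta_m$ carry the subscript $m$, and $\hat\phi^m_t$ is its lifted flow. Objects without a subscript belong to $\eta$.

\begin{prop}\label{prop:induction}
There are forms $\eta_m$ of order $m$ and closed neighborhoods $\NNN_m\subset\NNN_{m-1}$ of $\eta_m$, of diameter at most $2^{-m}$, such that every $\eta\in\NNN_m$ has the following properties.
\begin{enumerate}
\item No saddle connection of $\eta$ meets $J$ fewer than $m$ times.
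\item If $x\in\hat J$ lies over $K_m(1/m)$ and $0\leq j\leq dq_m$, then $\hat T^jx$ is within $1/m$ of $\hat T_m^jx$.
\item If $\Omega\in\KKK_m$ and $|t|\leq w_m^{-2}$, then $\hat\phi_t$ is uniformly within $1/m$ of $\hat\phi^m_t$.
\item For each $\theta=1/k$ with $8\leq k<m$ there is $G\subset J$ with $|J\setminus G|\leq2C_1\theta$ such that, for $Z=P,Q$,
$$|S_n\Psi^Z(x)-\sigma_Zn\tau_{m-1}|\leq2C_1n/\theta^2$$
whenever $L_{m-1}\leq n\leq4L_m$, $x\in G$ and $T^nx\in G$.
\end{enumerate}
The ratio $\lambda_{m+1}$ may be either $\lambda_m$ or $2\lambda_m$, and this choice may be made after $\eta_m$ and $\NNN_m$ are fixed.
\end{prop}
\begin{proof}
Obtain $\eta_1$ by twisting $\eta_0$, and $\eta_m$ by twisting $\eta_{m-1}$ with the chosen ratio. Take $N$ so large that $\eta_m$ has order $m$ and lies in the interior of $\NNN_{m-1}$. For $m\geq2$ require also that $L_m>2L_{m-1}$ and that Lemma~\ref{lem:long} applies to the finitely many $\theta$ in (4).

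It remains to see that (1)--(4) hold for all $\eta$ near $\eta_m$. Property (1) says that finitely many points, depending continuously on $\eta$, avoid $D$. Property (3) follows from Gronwall's inequality. On each compact set $K_m(\theta)$ and for each fixed $j$, the maps $T^j$ and the functions $\Psi^Z\circ T^j$ converge uniformly to those of $\eta_m$ as $\eta\to\eta_m$, and the same holds on the cover. This gives (2). For (4), take the set given by Lemma~\ref{lem:long} and shorten each of its arcs slightly at both ends to get $G$. If $\eta$ is close enough to $\eta_m$, $n\leq4L_m$, and $x,T^nx\in G$, then $T_m^nx$ lies in the unshortened set and the two Birkhoff sums differ by at most $1$.
\end{proof}

For any such sequence the neighborhoods $\NNN_m$ shrink to a single form $\eta\in\NNN_0$, which we call the \emph{limit form}. By (1) it has no saddle connections. In the next three lemmas $\eta$ is a limit form and $\Omega$ belongs to some $\KKK_k$.

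\begin{lemma}\label{lem:ergodic}
The lifted flow is ergodic.
\end{lemma}
\begin{proof}
Since $\chi(M_m)\equiv1\pmod d$, the preimage $\hat M_m$ is a single cylinder. So $\hat T_m$ permutes the $dq_m$ arcs of $\hat M_m\cap\hat J$ cyclically. These arcs have length $w_m\to0$, and the measure of their complement tends to $0$. For a continuous function $u$ on $\hat J$, the averages of $u$ over the periodic orbits in $\hat M_m$ therefore converge uniformly to the mean of $u$. By (2), the averages of $u$ along $dq_m$ iterates of $\hat T$ converge in measure to the same constant. Hence the projection of $u$ to the invariant functions is constant. So $\hat T$ is ergodic, and so is the flow.
\end{proof}

\begin{lemma}\label{lem:mixing}
If $\lambda_m\to\infty$ and $c_P\neq c_Q$, the lifted flow is mixing.
\end{lemma}
\begin{proof}
Fix $\theta=1/k$ with $k\geq8$. Given a large $\ell$, choose $m$ with $2L_{m-1}\leq\ell<2L_m$, and take the set $G$ of (4). The function $h$ of Lemma~\ref{lem:roof} is integrable. By Markov's inequality we can remove from $G$ a set of measure $O(\theta)$ so that $S_{\lfloor2\ell\rfloor}|h|\leq\ell/\theta$ on what is left. If $\ell/2\leq n\leq2\ell$ and $x,T^nx\in G$, then
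$$S_nf'(x)=-c_PS_n\Psi^P(x)-c_QS_n\Psi^Q(x)+S_nh(x)=n\bigl((c_P-c_Q)\tau_{m-1}+O(\theta^{-2})\bigr).$$
The implied constants do not depend on $\ell$ or $\theta$, and $\tau_{m-1}\geq\frac45\log\lambda_{m-1}\to\infty$ as $\ell\to\infty$. The return time of $\hat J$ is the lift of $f$. So the preimages of the sets $G$ satisfy the hypothesis of Proposition~\ref{prop:shear} on $\hat X$.
\end{proof}

\begin{lemma}\label{lem:singular}
If the ratios $\lambda_m$ are bounded, the spectrum of the lifted flow is singular to every Rajchman measure.
\end{lemma}
\begin{proof}
Here constants may depend on $\Omega$, $d$ and $\sup\lambda_m$, but not on $m$. Label the closed orbits of $\hat\phi^m$ in $\hat M_m$ by their height $y\in(0,w_m)$, and let $\Pi_m(y)$ be the period. If $x\in M_m\cap J$ has height $y$, then $\Pi_m(y)=d\,S_{q_m}f_m(x)$, the sum being taken along $T_m$.

The points of this orbit are at least $w_m$ apart and at distance at least $\vartheta(x)w_m$ from $D_m$. So Lemma~\ref{lem:roof} gives
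$$S_{q_m}|h_m|(x)\leq C(\vartheta(x)w_m)^{-1/2}+C\sum_{j=1}^{q_m}(jw_m)^{-1/2}\leq\frac{C}{\vartheta(x)w_m}.$$
Together with \eqref{eq:closed}, this shows that $|\Pi_m'(y)|\leq C/\min(y,w_m-y)$. Put $t_m=\Pi_m(w_m/2)$ and $r_m(y)=\Pi_m(y)-t_m$. Integrating,
\begin{equation}\label{eq:tail}
|r_m(y)|\leq C\log\frac{w_m}{2\min(y,w_m-y)}.
\end{equation}
The area of $\hat M_m$ is $\int\Pi_m(y)\,dy$, so \eqref{eq:tail} implies $t_m\leq C/w_m$. In particular $t_m\leq w_m^{-2}$ for large $m$. Also $t_m\geq q_m/C\to\infty$.

Regard $r_m$ as a function on $\hat M_m$. The area of the set where $|r_m|>b$ is the integral of $t_m+r_m(y)$ over the corresponding heights. By \eqref{eq:tail} it is at most $Ce^{-b/C}$. The area of the complement of $\hat M_m$ tends to $0$, because $|I_m\cap J|\to0$ and the functions $f_m$ are bounded in $L^2$.

Let $\Lambda_m$ be the image of the area measure on $\hat M_m$ under $p\mapsto(p,r_m(p))$. These measures on $\hat X\times\R$ are tight. Pass to a subsequence converging to $\Lambda$. The first marginal of $\Lambda$ is area. Each $\Lambda_m$ is invariant under $\hat\phi^m_s\times\mathrm{id}$, and $\hat\phi^m_s\to\hat\phi_s$ uniformly for bounded $s$. So $\Lambda$ is invariant under $\hat\phi_s\times\mathrm{id}$. For each Borel set $E\subset\R$, the measure $\Lambda(\cdot\times E)$ is thus invariant and dominated by area. By Lemma~\ref{lem:ergodic} it is a multiple of area. Hence $\Lambda$ is the product of area with a probability measure $\pi$, and $\pi$ has exponential tails.

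On $\hat M_m$ we have $\hat\phi^m_{t_m}p=\hat\phi^m_{-r_m(p)}p$. Using (3), we get for continuous $u$ and $v$
$$\langle U_{t_m}u,v\rangle=\int u(\hat\phi^m_{-r}p)\,\overline{v(p)}\,d\Lambda_m(p,r)+o(1)\longrightarrow\int\langle U_{-r}u,v\rangle\,d\pi(r).$$
The operators are uniformly bounded, so this holds for all $u,v\in L^2$. Now apply Lemma~\ref{lem:weak}.
\end{proof}

It remains to let the ratios grow without losing singularity. Let $u_1,u_2,\dots$ be dense in $C(\hat X)$. Let $\OOO_k$ be the set of $\eta\in\NNN_0$ with the following property. For every $\Omega\in\KKK_k$ and every $j\leq k$ there is a continuous $F:\R\to[0,1]$ such that
\begin{equation}\label{eq:open}
\int F\,d\nu<\frac1k,\qquad\int(1-F)\,d\mu_{u_j}<\frac1k,
\end{equation}
where $\mu_{u_j}$ is the spectral measure for the lifted flow of $(\eta,\Omega)$. For each $t$, the number $\langle U_tu_j,u_j\rangle$ is continuous in $(\eta,\Omega)$. By L\'evy's continuity theorem, $\mu_{u_j}$ is weakly continuous in $(\eta,\Omega)$. Since $\KKK_k$ is compact, $\OOO_k$ is open in $\NNN_0$.

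Suppose the construction has been carried out up to some order. Continue it with the ratio held constant. By Lemma~\ref{lem:singular}, the resulting limit form has spectrum singular to $\nu$ for every $\Omega\in\KKK_k$, so it belongs to $\OOO_k$. The neighborhoods $\NNN_m$ shrink to this form, and hence $\NNN_m\subset\OOO_k$ for some $m$. We stop at this $m$, discard the later steps, and double the ratio at the next step.

Doing this for $k=1,2,\dots$ in succession gives a sequence with $\lambda_m\to\infty$ whose limit form $\eta$ lies in every $\OOO_k$. Let $\Omega$ be a smooth area form. By \eqref{eq:open}, any measure dominated by both $\nu$ and $\mu_{u_j}$ has mass less than $2/k$ for all large $k$. So $\mu_{u_j}$ is singular to $\nu$. The $u_j$ are dense in $L^2$, so the whole spectrum is singular to $\nu$. The lifted flow is ergodic by Lemma~\ref{lem:ergodic}, and it is mixing when $c_P\neq c_Q$ by Lemma~\ref{lem:mixing}. This proves Theorem~\ref{thm:general}.

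\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:disjoint}}
We use two classical results. By a theorem of Maier (\cite{Ma}), if an area-preserving flow in genus at least $2$ has only saddles as fixed points and has no saddle connections, then every half orbit that does not converge to a saddle is dense. By a theorem of Calabi (\cite{Ca}), a closed $1$-form with nondegenerate zeroes is harmonic for some smooth Riemannian metric, provided that every point where it does not vanish lies on a closed curve along which it is positive.

Apply Theorem~\ref{thm:general} with $\nu$ a Gaussian measure, which is Rajchman and equivalent to Lebesgue measure. Every regular point of $\eta$ has a dense half orbit. Closing up a long piece of it and tilting slightly gives a closed transversal through the point. So $\eta$ is harmonic for some metric. In the complex structure given by isothermal coordinates, $\eta$ is the real part of a holomorphic $1$-form, and so it is real analytic.

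Choose a real analytic area form $\Omega$ for this structure. The weight of a saddle is proportional to the density of $\Omega$ there. After multiplying $\Omega$, if necessary, by a positive analytic function with different values at $P$ and $Q$, we have $c_P\neq c_Q$. The lifted flow on $\hat X$ is then real analytic and mixing, and its spectrum is purely singular. It has $2d=2g-2$ nondegenerate saddles and no saddle connections. This proves Theorem~\ref{thm:main}.

For Theorem~\ref{thm:disjoint}, let $\nu_j$ be a probability measure in the maximal spectral type of the $j$th given flow on functions of mean zero. It is Rajchman because that flow is mixing. Add $\sum_j2^{-j}\nu_j$ to the Gaussian measure and repeat the argument with this $\nu$. The flow obtained is spectrally disjoint from all the given ones. It follows that a maximal family of pairwise spectrally disjoint flows satisfying Theorem~\ref{thm:main}, in a given genus, cannot be countable.

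\begin{thebibliography}{CFKU}

\bibitem[AnKa]{AnKa} D.~V. Anosov and A.~B. Katok, \emph{New examples in smooth ergodic theory. Ergodic diffeomorphisms}, Trudy Moskov. Mat. Ob\v{s}\v{c}. \textbf{23} (1970).

\bibitem[Ca]{Ca} E. Calabi, \emph{An intrinsic characterization of harmonic one-forms}, in Global Analysis (Papers in Honor of K. Kodaira), Univ. Tokyo Press, 1969.

\bibitem[CFKU]{CFKU} J. Chaika, K. Fr\k{a}czek, A. Kanigowski and C. Ulcigrai, \emph{Singularity of the spectrum for smooth area-preserving flows in genus two and translation surfaces well approximated by cylinders}, Comm. Math. Phys. \textbf{381} (2021).

\bibitem[ChWr]{ChWr} J. Chaika and A. Wright, \emph{A smooth mixing flow on a surface with nondegenerate fixed points}, J. Amer. Math. Soc. \textbf{32} (2019).

\bibitem[CHM]{CHM} Y. Cheung, P. Hubert and H. Masur, \emph{Topological dichotomy and strict ergodicity for translation surfaces}, Ergodic Theory Dynam. Systems \textbf{28} (2008).

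\bibitem[Fa]{Fa} B. Fayad, \emph{Smooth mixing flows with purely singular spectra}, Duke Math. J. \textbf{132} (2006).

\bibitem[FFK]{FFK} B. Fayad, G. Forni and A. Kanigowski, \emph{Lebesgue spectrum of countable multiplicity for conservative flows on the torus}, J. Amer. Math. Soc. \textbf{34} (2021).

\bibitem[FKZ]{FKZ} B. Fayad, A. Kanigowski and R. Zelada, \emph{A non-mixing Arnold flow on a surface}, arXiv:2308.01247.

\bibitem[FKU]{FKU} K. Fr\k{a}czek, A. Kanigowski and C. Ulcigrai, \emph{Singularity of the spectrum of typical minimal smooth area-preserving flows in any genus}, arXiv:2505.13193.

\bibitem[FrLe1]{FrLe1} K. Fr\k{a}czek and M. Lema\'nczyk, \emph{On symmetric logarithm and some old examples in smooth ergodic theory}, Fund. Math. \textbf{180} (2003).

\bibitem[FrLe2]{FrLe2} K. Fr\k{a}czek and M. Lema\'nczyk, \emph{A class of special flows over irrational rotations which is disjoint from mixing flows}, Ergodic Theory Dynam. Systems \textbf{24} (2004).

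\bibitem[Ho]{Ho} B. Host, \emph{Mixing of all orders and pairwise independent joinings of systems with singular spectrum}, Israel J. Math. \textbf{76} (1991).

\bibitem[KhSi]{KhSi} K.~M. Khanin and Ya.~G. Sinai, \emph{Mixing of some classes of special flows over rotations of the circle}, Funct. Anal. Appl. \textbf{26} (1992).

\bibitem[Ko]{Ko} A.~V. Kochergin, \emph{On mixing in special flows over a shifting of segments and in smooth flows on surfaces}, Mat. Sb. \textbf{96} (1975).

\bibitem[Ma]{Ma} A.~G. Maier, \emph{Trajectories on closed orientable surfaces}, Mat. Sb. \textbf{12} (1943).

\bibitem[Ra]{Ra} D. Ravotti, \emph{Quantitative mixing for locally Hamiltonian flows with saddle loops on compact surfaces}, Ann. Henri Poincar\'e \textbf{18} (2017).

\bibitem[Ry]{Ry} V.~V. Ryzhikov, \emph{Weak limits of powers, simple spectrum of symmetric products, and rank-one mixing constructions}, Sb. Math. \textbf{198} (2007).

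\bibitem[Ul1]{Ul1} C. Ulcigrai, \emph{Absence of mixing in area-preserving flows on surfaces}, Ann. of Math. \textbf{173} (2011).

\bibitem[Ul2]{Ul2} C. Ulcigrai, \emph{Slow chaos in surface flows}, arXiv:2010.06231.

\end{thebibliography}

\end{document}
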